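\documentclass[12pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{df}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PR}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\title{Random field solutions to scalar conservation laws driven by L\'evy space-time white noises}
\author{Claude}
\date{Autonomous unpublished manuscript}

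\begin{document}
\maketitle

\begin{abstract}
We determine all the L\'evy space-time white noises $\dot X$ for which the conservation law $\partial_tu+\partial_xf(u)=\dot X$ on the real line has a random field solution. The flux is coercive, grows like $|u|^p$ with $p>1$, and need not be convex. A solution exists if and only if the truncated variance $V(r)$ of the noise satisfies $\int_0^1V(r)^{2/3}\dd r/r<\infty$ and the large jumps have a moment of order $1-1/p$. In that case there is a unique entropy solution, and it is the limit of the Kruzhkov solutions driven by mollified noise. In particular, the inviscid Burgers equation with $\alpha$-stable noise is solvable exactly when $1/2<\alpha<2$, although the linear transport equation has no random field solution.
\end{abstract}

{\small\noindent\emph{MSC 2020:} Primary 60H15, 35L65; Secondary 60G60, 60G51, 49L25.

\noindent\emph{Key words and phrases.} Scalar conservation law, Burgers equation, L\'evy white noise, random field solution, entropy solution, $\alpha$-stable noise.}

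\section{Introduction}

This article concerns the scalar conservation law
\begin{equation}\label{eq}
\partial_tu+\partial_xf(u)=\dot X\quad(t>0,\ x\in\R),\qquad u(0,\cdot)=u_0,
\end{equation}
where $\dot X$ is a L\'evy space-time white noise and the flux $f$ grows like $|u|^p$ for some $p>1$. The basic example is the inviscid Burgers equation, $f(u)=u^2/2$. To give $f(u)$ its ordinary meaning, one needs $u$ to be a function, that is, a random field solution.

For linear equations with symmetric pure jump noise, Dalang and Humeau \cite{DH} proved that the generalized solution can be represented by a random field only if the fundamental solution is a function that can be integrated against the noise. Nonlinear equations with L\'evy white noise have been solved by building on such a fundamental solution: see \cite{Ch,BCL} for the heat equation and \cite{TW} for the viscous Burgers equation. This approach does not apply to \eqref{eq}. The linearization of \eqref{eq} at a constant is a transport equation, whose fundamental solution is a measure carried by a half-line. If \eqref{eq} has a function-valued solution, it is because of the nonlinearity.

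The theory of entropy solutions has been extended to stochastic forcing in \cite{EKMS,FN,DV} for Gaussian noise and in \cite{BKM,YBD} for jump noise. In these works the noise is white in time but regular in $x$. Initial data that are measures were treated in \cite{LP}. We know of no earlier well-posedness result for \eqref{eq} with a noise of infinite activity that is white in both variables. We address three questions.
\begin{itemize}
\item[(1)] For which L\'evy white noises does \eqref{eq} have a random field solution?
\item[(2)] Is there an entropy condition that selects exactly one solution, and is this solution the limit of those driven by smooth noises?
\item[(3)] What happens for $\alpha$-stable noises, and near the Gaussian noise?
\end{itemize}
If the noise has characteristic triplet $(b,\sigma^2,\nu)$, the answer to (1) is: if and only if
\[
\int_0^1\Big(\sigma^2+\int_{|z|\le r}z^2\,\nu(\mathrm dz)\Big)^{2/3}\frac{\mathrm dr}r<\infty
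\qquad\text{and}\qquad\int_{|z|>1}|z|^{1-1/p}\,\nu(\mathrm dz)<\infty .
\]
The first condition does not depend on the flux. When it fails, there is no weak solution in any open set. No symmetry of the noise and no convexity of the flux are assumed.

The role played by the fundamental solution in the linear theory is taken here by the amount of noise that lies to the left of a curve. For Gaussian noise, the optimization of this quantity over curves is a critical problem. It was studied by Otto, Palmieri and Wagner \cite{OPW,OP}, following Leighton and Shor \cite{LS}, Talagrand \cite{Ta} and Ding and Wirth \cite{DW}. Our exponent $2/3$ reflects the scaling found in these works, and we borrow from them the decomposition of curves by scales and the greedy construction of bad curves. To handle jumps, we use truncation and bracketing, as in the sufficient conditions of \cite{BP,AF} for the regularity of set-indexed L\'evy processes. Our uniqueness proof carries out the doubling of variables of \cite{Kr,CL} along pairs of curves. It also uses the known device of multiplying one solution by a constant close to $1$ (see for instance \cite{DL}).

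The two notions of solution are introduced in Section \ref{sec:notions}. In Section \ref{sec:curves}, we define the noise along all curves of finite energy at once; the main estimate is Theorem \ref{th:max}. Question (2) is answered by Theorem \ref{th:wp} in Section \ref{sec:wp}. Section \ref{sec:nec} proves the necessity of the two conditions, and the answer to (1) is Theorem \ref{th:main}. Question (3) is treated in Section \ref{sec:ex}.

\section{Notations and main definitions}

We write $\cD(O)$ for the test functions on an open set $O$ and $\cD'(O)$ for the distributions. Let $\dot X$ be a L\'evy white noise on $\R^2$ with triplet $(b,\sigma^2,\nu)$:
\[
X(\mathrm dt,\mathrm dx)=b\dd t\dd x+\sigma W(\mathrm dt,\mathrm dx)+\int_{|z|\le1}z\,\tilde J(\mathrm dt,\mathrm dx,\mathrm dz)+\int_{|z|>1}z\,J(\mathrm dt,\mathrm dx,\mathrm dz).
\]
Here $W$ is a Gaussian white noise, $J$ is an independent Poisson random measure with intensity $\mathrm dt\dd x\,\nu(\mathrm dz)$, and $\tilde J$ is the compensated measure. The integral $\scal{\dot X}g$ is defined for bounded measurable $g$ with bounded support. It is continuous in probability under bounded a.e.\ convergence with a common bounded support \cite{RR}. We fix a version of $\dot X$ that is a random distribution \cite[Corollary 4.2]{Wa}, and we set
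\[
V(r)=\sigma^2+\int_{|z|\le r}z^2\,\nu(\mathrm dz).
\]
Let $\cT$ be the set of $t\ge0$ that are not the time of an atom of $J$. Almost surely, $0\in\cT$, the set $\R_+\setminus\cT$ is countable, and distinct atoms have distinct times.

Throughout, $p>1$, $q=p/(p-1)$ and $q_0=\min(q,2)$. The initial condition is $u_0\in L^\infty(\R)$, and $h_0(x)=\int_0^xu_0$. We use the following hypotheses.
\begin{itemize}
\item[\textbf{(F)}] $f\in C^1(\R)$, and there are $c_f,C_f>0$ such that for all $u$,
\[
|f'(u)|\le C_f(1+|u|^{p-1}),\qquad uf'(u)-f(u)\ge c_f|u|^p-C_f .
\]
\item[\textbf{(H1)}] $\int_0^1V(r)^{2/3}\dd r/r<\infty$. (This forces $\sigma=0$.)
\item[\textbf{(H2)}] $\int_{|z|>1}|z|^{1/q}\,\nu(\mathrm dz)<\infty$.
\end{itemize}
Hypothesis (F) puts no restriction on the shape of $f$ on a bounded interval. Integrating $(f(u)/u)'$ over $|u|\ge1$ shows that it implies
\begin{equation}\label{coer}
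c|u|^p-C\le f(u)\le C(1+|u|^p).
\end{equation}

A \emph{curve} is a function $\gamma\in W^{1,q}([s,t])$, for some $s<t$. We set
\[
\cE(\gamma)=\int_s^t|\dot\gamma|^q,\qquad\cN(\gamma)=1+\|\gamma\|_\infty^q+\cE(\gamma),\qquad
\chi_\gamma(r,y)=\one_{(s,t]}(r)\big(\one_{\{y\le\gamma(r)\}}-\one_{\{y\le0\}}\big).
\]
The constant curve equal to $x$ is denoted by $\bar x$. By H\"older's inequality,
\begin{equation}\label{holder}
|\gamma(r)-\gamma(r')|\le|r-r'|^{1/p}\cE(\gamma)^{1/q},\qquad
\cN(\gamma)\le C_T\big(1+|\gamma(t)|^q+\cE(\gamma)\big)\ \text{ if }t-s\le T .
\end{equation}
A \emph{forcing} is a real functional $\gamma\mapsto F[\gamma]$ that is additive under concatenation of curves. We let
\[
\|F\|_T=\sup\big\{|F[\gamma]|/\cN(\gamma):[s,t]\subset[-T,T]\big\}.
\]
A locally finite signed measure $\mu$ defines the forcing $\mu[\gamma]=\int\chi_\gamma\dd\mu$. The measures used below consist of a bounded density and locally finitely many atoms, at distinct times. A curve can be pushed off these atoms without changing the side on which they lie. Hence our suprema over curves can be restricted to countable families, and they are measurable.

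\section{Notions of solution to a conservation law}\label{sec:notions}

\subsection{Random field solution}

\begin{df}\label{df:rf}
A \emph{random field solution} to \eqref{eq} is a jointly measurable random field $u$ with sample paths in $L^p_\loc([0,\infty)\times\R)$ such that for all $\varphi\in\cD(\R^2)$, a.s.,
\begin{equation}\label{weak}
\int_0^\infty\!\!\int_\R\big(u\,\partial_t\varphi+f(u)\,\partial_x\varphi\big)\dd x\dd t+\int_\R u_0\,\varphi(0,\cdot)\dd x+\scal{\dot X}{\one_{\{t>0\}}\varphi}=0 .
\end{equation}
\end{df}

By \eqref{coer}, the integrability requirement says exactly that $f(u)$ is locally integrable.

\subsection{Entropy solution}

Weak solutions are not unique, even without noise. Kruzhkov's inequalities \cite{Kr} would involve the product of $\dot X$ with $\operatorname{sgn}(u-k)$, which has no meaning here. We also compare $u$ with the constants $k$, but we do so through a primitive $h$ of $u$ and along curves.

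For $a>0$, let $a^*=(aq)^{1-p}/p$, so that $\sup_v(Pv-a|v|^q)=a^*|P|^p$. Define
\[
f_a^-(k)=\inf_u\{f(u)+a^*|u-k|^p\},\qquad f_a^+(k)=\sup_u\{f(u)-a^*|u-k|^p\}.
\]
By (F) and Young's inequality, $|f(u)-f(k)|\le\beta(1+|k|^p)+C\beta^{1-p}|u-k|^p$ for $0<\beta\le1$. So there is $C_0\ge1$ such that
\begin{equation}\label{fa}
|f_a^\pm(k)-f(k)|\le C_0\,a\,(1+|k|^p),\qquad0<a\le1/C_0 .
\end{equation}

\begin{df}\label{df:pot}
An \emph{entropy potential} for a forcing $F$ is a function $h:\cT\times\R\to\R$ with $h(0,\cdot)=h_0$ such that for all $s<t$ in $\cT$, all $x,k\in\R$ and all $0<a\le1/C_0$,
\begin{align}
h(t,x)-kx&\le\sup_\gamma\big\{h(s,\gamma(s))-k\gamma(s)+F[\gamma]-a\cE(\gamma)\big\}-f_a^-(k)(t-s),\label{sub}\\
h(t,x)-kx&\ge\inf_\gamma\big\{h(s,\gamma(s))-k\gamma(s)+F[\gamma]+a\cE(\gamma)\big\}-f_a^+(k)(t-s),\label{super}
\end{align}
where $\gamma$ runs over the curves on $[s,t]$ with $\gamma(t)=x$.
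\end{df}

Under (H1) and (H2), Proposition \ref{pr:version} will provide a forcing $X[\cdot]$ such that $X[\gamma]=\scal{\dot X}{\chi_\gamma}$ a.s.\ for each $\gamma$.

\begin{df}\label{df:ent}
Assume \emph{(F)}, \emph{(H1)} and \emph{(H2)}. An \emph{entropy solution} to \eqref{eq} is a random field solution $u$ such that a.s., $u=\partial_xh$ in the sense of distributions for an entropy potential $h$ for $X[\cdot]$.
\end{df}

No growth condition at infinity is imposed. We next relate this definition to the classical theory. Let $G$ be smooth, and bounded together with its derivatives on each strip $[0,T]\times\R$. The problem
\begin{equation}\label{HJ}
\partial_th+f(\partial_xh)=G,\qquad h(0,\cdot)=h_0,
\end{equation}
has a unique viscosity solution that is Lipschitz on these strips, and Lipschitz sub- and supersolutions of such equations obey the comparison principle \cite{CL,Ba}. Its derivative $\partial_xh$ is the Kruzhkov solution of $\partial_tu+\partial_xf(u)=\partial_xG$, since both arise as vanishing viscosity limits \cite{Kr,CL}.

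\begin{lem}\label{lem:classical}
The solution of \eqref{HJ} is an entropy potential for $F[\gamma]=\int G(r,\gamma(r))\dd r$.
\end{lem}

\begin{proof}
Since $f(u)\le f_a^+(k)+a^*|u-k|^p$, the function $w=h-kx$ is a viscosity supersolution of $\partial_tw+a^*|\partial_xw|^p=G-f_a^+(k)$. By the Lax--Oleinik formula, the right-hand side of \eqref{super} is the solution of this equation that equals $w$ at time $s$. Comparison gives \eqref{super}. The proof of \eqref{sub} is the same, with the Hamiltonian $-a^*|\cdot|^p$.
\end{proof}

\section{When is the noise defined along all curves?}\label{sec:curves}

\subsection{A maximal inequality}

\begin{theo}\label{th:max}
Let $Y=\int z\,\tilde J(\cdot,\mathrm dz)$, where $\nu$ is carried by a compact subset of $\R\setminus\{0\}$ and $\sigma=0$. Suppose that
\[
\Theta:=V(\infty)^{2/3}+\int_0^1V(r)^{2/3}\frac{\mathrm dr}r\le1 .
\]
There are a constant $C$, depending only on $q$, and a random variable $Z\ge0$ with $\E Z\le C\Theta$, such that a.s., for all curves $\gamma$ on $[0,1]$ with $\gamma(0)=0$,
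\[
|Y[\gamma]|\le C\sqrt\Theta\,(1+\cE(\gamma))+Z .
\]
\end{theo}

\begin{proof}
\emph{Step 1: scales.} We may assume $\nu\ne0$. Let $\tau_0=V(\infty)^{1/3}$ and $\tau_k=V(2^{-k})^{1/3}$ for $k\ge1$. Set
\[
s_k=\max_{j\le k}2^{j-k}\tau_j,\qquad\delta_k=2^{-k}s_k,\qquad r_k=2^{-k}s_k^2 .
\]
Then $s_k/2\le s_{k+1}\le s_k\le1$, and therefore
\begin{equation}\label{scales}
r_k/8\le r_{k+1}\le r_k/2,\qquad V(r_k)\le s_k^3,\qquad\sum_ks_k^2\le\frac43\sum_k\tau_k^2\le2\Theta .
\end{equation}

\emph{Step 2: coding the curves.} Extend $\gamma$ by $0$ to negative times. Let $\gamma_k$ be its affine interpolation at the points $i2^{-k}$, and $\gamma_{-1}=0$. The functions $\Delta_j=\dot\gamma_j-\dot\gamma_{j-1}$ are dyadic martingale differences. Set
\[
e_j=\|\Delta_j\|_{L^{q_0}},\qquad\beta=1-1/q_0,\qquad\bar e_k=\sum_{j\ge0}2^{-\beta|j-k|}e_j .
\]
Burkholder's inequality \cite{Bu} states that $\|(\sum\Delta_j^2)^{1/2}\|_{L^m}$ and $\|\sum\Delta_j\|_{L^m}$ are comparable for $1<m<\infty$. Since $q_0\le2$, Minkowski's inequality then gives
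\begin{equation}\label{ek}
\sum_k\bar e_k^2\le C\sum_je_j^2\le C\cE(\gamma)^{2/q}.
\end{equation}
The absolute values of the jumps of $\Delta_j$ add up to at most $2^{j+1}e_j$. Hence
\begin{equation}\label{second}
\sum_{0\le i<2^k}\big|\gamma((i+1)2^{-k})-2\gamma(i2^{-k})+\gamma((i-1)2^{-k})\big|\le2^{-k}\sum_{j\le k}2^{j+1}e_j\le2\bar e_k .
\end{equation}
Let $I$ run over the $2^k$ dyadic intervals of length $2^{-k}$. For $j>k$, we have $\sup_I|\gamma_j-\gamma_{j-1}|\le2^{-j}\sup_I|\Delta_j|\le2^{-\beta j}\|\Delta_j\|_{L^{q_0}(I)}$. By H\"older's inequality,
\begin{equation}\label{width}
\sum_I\sup_I|\gamma-\gamma_k|\le\sum_{j>k}2^{-\beta(j-k)}e_j\le\bar e_k .
\end{equation}

Let $n_i=\lfloor\gamma(i2^{-k})/\delta_k\rfloor$, let $g_k$ be the affine interpolation of the values $\delta_kn_i$, and let $m_I=\lceil\sup_I|\gamma-g_k|/\delta_k\rceil$. The \emph{word} $w_k=w_k(\gamma)\in\mathbb Z^{2^{k+1}}$ lists the integers $n_{i+1}-2n_i+n_{i-1}$, $0\le i<2^k$, and the integers $m_I$. Define the length of a word by $|w|=\sum_l(1+|w(l)|)$. Since $\sum_{n\in\mathbb Z}e^{-1-|n|}<1$, we have $\sum_we^{-|w|}\le1$ for each $k$. By \eqref{second} and \eqref{width}, $|w_k|\le6\cdot2^k+3\bar e_k/\delta_k$. So by \eqref{scales} and \eqref{ek},
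\begin{equation}\label{length}
\sum_kr_k|w_k|\le\sum_k(6s_k^2+3s_k\bar e_k)\le C\sqrt\Theta\,(1+\cE(\gamma)).
\end{equation}
Since $n_{-1}=n_0=0$, the word $w_k$ determines $g_k$. It also determines the band
\[
B_k=\bigcup_I\{(t,y):t\in I,\ |y-g_k(t)|\le\delta_km_I\}.
\]
We have $|\chi_\gamma-\chi_{g_k}|\le\one_{B_k}$, and the area of $B_k$ is at most $2^{1-k}\delta_k|w_k|$. By \eqref{scales},
\begin{equation}\label{band}
r_k^{-2}\,V(r_k)\,|B_k|\le2|w_k| .
\end{equation}

\emph{Step 3: chaining.} Let $Y_k$ be the part of $Y$ made of the compensated jumps with $|z|\le r_k$; it vanishes for large $k$. With $g_{-1}=0$, summation by parts gives
\begin{equation}\label{chain}
Y_0[\gamma]=\sum_{k\ge0}\big(Y_k[g_k]-Y_k[g_{k-1}]\big)+\sum_{k\ge0}\int(\chi_\gamma-\chi_{g_k})\dd(Y_k-Y_{k+1}).
\end{equation}
We use two facts. First, $\log\E\exp\int\theta\dd\tilde J\le\int\theta^2\dd t\dd x\,\nu(\mathrm dz)$ if $|\theta|\le1$. Second, suppose that countably many variables satisfy $\E e^{\pm\xi_w}\le e^{Cl_w}$, where $\sum_we^{-l_w}\le1$. Then $|\xi_w|\le(C+1)l_w+Z'$ for all $w$, where
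\[
Z'=\log\Big(1+\sum_{w,\pm}e^{\pm\xi_w-(C+1)l_w}\Big),\qquad\E Z'\le\log3 .
\]

Index the variables $r_k^{-1}(Y_k[g_k]-Y_k[g_{k-1}])$ by the pairs $(w_k,w_{k-1})$ that come from some curve, with $|w_{-1}|=0$. The area between $g_k$ and $g_{k-1}$ is at most $|B_k|+|B_{k-1}|$ if $k\ge1$, and at most $\delta_0|w_0|$ if $k=0$. By \eqref{scales}, \eqref{band} and the two facts,
\[
|Y_k[g_k]-Y_k[g_{k-1}]|\le r_k\big(C|w_k|+C|w_{k-1}|+Z_k\big),\qquad\E Z_k\le\log3 .
\]
The $k$th term of the second sum in \eqref{chain} is bounded in absolute value by
\[
\int_{B_k}\int_{r_{k+1}<|z|\le r_k}|z|\dd\tilde J+2|B_k|\frac{V(r_k)}{r_{k+1}}\le r_k\big(C|w_k|+Z_k'\big),\qquad\E Z_k'\le\log3,
\]
for the same reasons. The variables $Z_k,Z_k'$ do not depend on $\gamma$, and $\sum r_k\le2\Theta$. With \eqref{length}, this proves the theorem for $Y_0$.

\emph{Step 4: the jumps larger than $r_0$.} We have $\int_{|z|>r_0}|z|\,\nu(\mathrm dz)\le V(\infty)/r_0=s_0$. So the total variation of $Y-Y_0$ on $[0,1]\times[-2^j,2^j]$ is bounded by a variable $A_j$ with mean at most $2^{j+2}s_0$ and variance at most $2^{j+1}s_0^3$. For all $j\ge0$,
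\[
A_j\le\E A_j+s_02^{jq}+Z'',\qquad\text{where }Z''=\sum_{i\ge0}\frac{(A_i-\E A_i)^2}{s_02^{iq}},\quad\E Z''\le Cs_0^2 .
\]
Take the smallest $j\ge0$ with $2^j\ge\|\gamma\|_\infty$. Then $2^{jq}\le1+2^q\cE(\gamma)$, so that $|(Y-Y_0)[\gamma]|\le Cs_0(1+\cE(\gamma))+Z''$. Since $s_0^2\le\Theta$, the proof is complete.
\end{proof}

\subsection{A version of the noise along curves}

Assume (H1). For $0<\eps\le1$, let $X^{>\eps}$ be the noise without its compensated jumps of size $|z|\le\eps$. It is a locally finite signed measure. We call a measure \emph{elementary} if it is the restriction of some $X^{>\eps}$ to a bounded rectangle.

\begin{prop}\label{pr:version}
Assume \emph{(H1)} and \emph{(H2)}. There is a random forcing $X[\cdot]$ such that $\|X-X^{>\eps}\|_T\to0$ in probability as $\eps\to0$, for all $T$. There is also a sequence $\ell_j\downarrow0$ such that the following hold a.s.
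\begin{itemize}
\item[(a)] For all $T,\delta>0$, there is an elementary measure $\mu$ with $\|X-\mu\|_T\le\delta$.
\item[(b)] For all rational $\eta>0$, $\xi_{\ell_j,\eta}\to0$ in $L^1_\loc(\R^2)$, where
\[
\xi_{\ell,\eta}(t,x)=\ell^{-1}\sup_\gamma\big\{|X[\gamma]-X[\bar x]|-\eta\cE(\gamma)\big\}.
\]
Here $\gamma$ and $\bar x$ are defined on $[t-\ell,t]$, $\gamma(t)=x$ and $\|\gamma-x\|_\infty<\ell^{1/(2p)}$.
\end{itemize}
\end{prop}

\begin{proof}
By (H1) and dominated convergence,
\[
\Theta_\eps:=V(\eps)^{2/3}+\int_0^1V(r\wedge\eps)^{2/3}\frac{\mathrm dr}r\longrightarrow0\qquad(\eps\to0).
\]
Let $Y=X^{>\eps'}-X^{>\eps}$, with $\eps'<\eps$. For $\tau\le T$, let $M_\tau$ be the supremum of $|Y[\gamma|_{[-T-1,\tau]}]|/(1+\cE(\gamma))$ over the curves on $[-T-1,T]$ that start at $0$. Then $M$ is a submartingale. An affine change of time multiplies $V$ by a constant, so Theorem \ref{th:max} gives $\E M_T\le C_T\sqrt{\Theta_\eps}$ for small $\eps$. Any curve on $[s,t]\subset[-T,T]$ extends to such a curve $\tilde\gamma$, affine before $s$ and constant after $t$, with $1+\cE(\tilde\gamma)\le\cN(\gamma)$. Hence $\|Y\|_T\le2\sup_{\tau\in\mathbb Q}M_\tau$. By Doob's inequality,
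\[
\PR(\|X^{>\eps'}-X^{>\eps}\|_T>\delta)\le C_T\sqrt{\Theta_\eps}/\delta .
\]
This defines $X[\cdot]$, and the convergence is a.s.\ along some sequence $\eps_n\to0$.

For fixed $\eps$, the total variations of $X^{>\eps}$ on the rectangles $[-T,T]\times(n,n+1]$ are i.i.d. By (H2), they have a moment of order $1/q<1$. By the Marcinkiewicz--Zygmund law of large numbers, $|X^{>\eps}|([-T,T]\times[-r,r])=o(r^q)$ a.s.\ as $r\to\infty$. So the restriction of $X^{>\eps}$ to $[-T,T]\times[-R,R]$ converges to $X^{>\eps}$ for $\|\cdot\|_T$ as $R\to\infty$. This proves (a).

For (b), write $X=X^{>\eps}+(X-X^{>\eps})$. The first part contributes at most
\[
\ell^{-1}|X^{>\eps}|\big([t-\ell,t]\times[x-\ell^{1/(2p)},x+\ell^{1/(2p)}]\big)
\]
to $\xi_{\ell,\eta}(t,x)$. The integral of this quantity over a compact set is $O(\ell^{1/(2p)})$ a.s. For the second part, use the coordinates $(r,y)\mapsto(t-\ell r,x+\ell y)$ and divide the noise by $\ell\le1$. The noise $X^{>\eps_n}-X^{>\eps}$ becomes one whose truncated variance is at most $V(\ell r\wedge\eps)\le V(r\wedge\eps)$, and energies are divided by $\ell$. Take $\eps$ so small that $\Theta_\eps\le1$ and $C\sqrt{\Theta_\eps}\le\eta$. By Theorem \ref{th:max} and Fatou's lemma, the second part contributes a variable of mean at most $2C\sqrt{\Theta_\eps}$, uniformly in $t,x,\ell$. Letting $\ell\to0$ and then $\eps\to0$, we see that $\xi_{\ell,\eta}\to0$ in $L^1_\loc$ in probability. A diagonal subsequence gives (b).
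\end{proof}

Until the end of Section \ref{sec:wp}, we work on the event where these conclusions hold, and constants may depend on $\omega$. Let $L(t,x)=X[\bar x|_{[0,t]}]$ for $t>0$, $L(0,x)=0$, and $L(t,x)=-X[\bar x|_{[t,0]}]$ for $t<0$. This L\'evy sheet is locally bounded, and $\partial_t\partial_xL=\dot X$.

\subsection{The mollified noise}

Let $\rho\in\cD((-1,1)^2)$ be a probability density and $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$, for $0<\eps\le1$. Let $\pi_\eps$ be the projection of $\R$ onto $[-1/\eps,1/\eps]$. Set
\[
G_\eps=(\partial_t\rho_\eps)*L(\cdot,\pi_\eps(\cdot)),\qquad\text{so that}\qquad\partial_xG_\eps=\rho_\eps*\big(\one_{\{|x|\le1/\eps\}}\dot X\big).
\]
This function satisfies the assumptions made on $G$ in \eqref{HJ}. For a forcing $F$, let $F_0=F$ and
\[
F_\eps[\gamma]=\int\rho_\eps(\tau,y)\,F\big[\pi_\eps\circ(\gamma(\cdot+\tau)-y)\big]\dd\tau\dd y .
\]
Then $\|F_\eps\|_T\le2^q\|F\|_{T+1}$. Moreover $X_\eps[\gamma]=\int G_\eps(r,\gamma(r))\dd r$: for measures this is Fubini's theorem, and it passes to the limit by Proposition \ref{pr:version}(a). For an elementary measure, $|\mu_\eps[\gamma]|\le|\mu|(\R^2)$. So for all $T,\eta>0$,
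\begin{equation}\label{growth}
|X_\eps[\gamma]|\le\eta\,\cN(\gamma)+C_{T,\eta},\qquad0\le\eps\le1,\quad[s,t]\subset[0,T].
\end{equation}

Because of the jumps, $X[\gamma]$ is not continuous in $\gamma$, and $\|X_\eps-X\|_T$ need not tend to $0$. The next lemma replaces these properties.

\begin{lem}\label{lem:shift}
Let $s<t$ be in $\cT$ and $\delta>0$. There are $\psi\in\cD((s,t))$ with $\|\dot\psi\|_\infty\le\delta$ and $\eps_0>0$ with the following property. For all $\eps,\eps'\in[0,\eps_0]$ and all curves $\gamma,\gamma'$ on $[s,t]$ with $\|\gamma+\psi-\gamma'\|_\infty\le\eps_0$,
\[
X_\eps[\gamma]\le X_{\eps'}[\gamma']+\delta\big(\cN(\gamma)+\cN(\gamma')\big).
\]
\end{lem}

\begin{proof}
Choose an elementary $\mu$ with $\|X-\mu\|_{t+1}\le2^{-q-1}\delta$. It is enough to prove the inequality for $\mu$, with $\delta/2$ in place of $\delta$. It is trivial unless $\cN(\gamma)+\cN(\gamma')\le4|\mu|(\R^2)/\delta$. So we may restrict to a bounded and equicontinuous family of curves, and it suffices to show that $\mu_\eps[\gamma]-\mu_{\eps'}[\gamma']\le\delta$. For small $\eps_0$, the projections $\pi_\eps$ play no role, since $\mu$ has compact support.

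Let $z_i\delta_{(t_i,y_i)}$ be the atoms of $\mu$. The $t_i$ are distinct and differ from $s$ and $t$. Choose $\psi$ with $z_i\psi(t_i)>0$ whenever $t_i\in(s,t)$, and multiply it by a small positive constant so that $\|\dot\psi\|_\infty\le\delta$. If this constant and then $\eps_0$ are small enough, the bounded density of $\mu$ contributes at most $\delta$ to $\mu_\eps[\gamma]-\mu_{\eps'}[\gamma']$. For small $\eps_0$, the atoms with $t_i\notin[s,t]$ contribute nothing. For the other atoms, equicontinuity shows that
\[
\big(\gamma'(t_i+\tau')-y'\big)-\big(\gamma(t_i+\tau)-y\big)
\]
has the sign of $z_i$ whenever $|\tau|,|\tau'|,|y|,|y'|\le\eps_0$. The map $x\mapsto\one_{\{y_i\le x\}}$ is nondecreasing, so their contribution is nonpositive.
\end{proof}

\section{Existence and uniqueness of the entropy solution}\label{sec:wp}

Let $h_\eps$ be the solution of \eqref{HJ} with $G=G_\eps$. Then $u_\eps=\partial_xh_\eps$ is the Kruzhkov solution of \eqref{eq} with the smooth noise $\rho_\eps*(\one_{\{|x|\le1/\eps\}}\dot X)$.

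\begin{theo}\label{th:wp}
Assume \emph{(F)}, \emph{(H1)} and \emph{(H2)}, and let $u_0\in L^\infty(\R)$.
\begin{itemize}
\item[(i)] Equation \eqref{eq} has an entropy solution $u$. Any two entropy solutions are a.s.\ equal a.e.
\item[(ii)] For every mollifier $\rho$, a.s.\ as $\eps\to0$, $u_\eps\to u$ weakly in $L^p_\loc([0,\infty)\times\R)$ and $f(u_\eps)\to f(u)$ in $\cD'((0,\infty)\times\R)$.
\item[(iii)] If $u'$ is the entropy solution with initial condition $u_0'$, then a.s., for a.e.\ $t$,
\[
\int_\R(u-u')_+(t,x)\dd x\le\int_\R(u_0-u_0')_+\dd x .
\]
\end{itemize}
\end{theo}

\subsection{A comparison principle}

\begin{lem}\label{lem:apriori}
Fix $T>0$. The following statements hold uniformly over $\eps\in[0,1]$, over the entropy potentials $h$ for $X_\eps$, and over times in $\cT\cap[0,T]$.
\begin{itemize}
\item[(a)] For each $\eta>0$, there is $C$ such that $|h(t,x)|\le\eta|x|^q+C$.
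\item[(b)] Given $k$, $a$ and $K$, there is $R$ such that for $|x|\le K$, the supremum in \eqref{sub} and the infimum in \eqref{super} can be restricted to curves with $\cN(\gamma)\le R$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), take $k=s=0$ and $a=1/C_0$ in \eqref{sub} and \eqref{super}. Since $h_0$ is Lipschitz, \eqref{growth} and \eqref{holder} give $|h_0(\gamma(0))|+|X_\eps[\gamma]|\le\eta|x|^q+a\cE(\gamma)+C$. For (b), the same estimates and (a) bound the braces in \eqref{sub} above by $C-\frac a2\cE(\gamma)$, while the constant curve gives a value at least $-C$. The infimum is treated in the same way.
\end{proof}

\begin{prop}\label{pr:comp}
Let $t\in\cT$ and $K,\theta>0$. There is $\eps_0>0$ with the following property. If $\eps,\eps'\in[0,\eps_0]$, and $h,h'$ are entropy potentials for $X_\eps,X_{\eps'}$, then $h(t,x)\le h'(t,x)+\theta$ for $|x|\le K$.
\end{prop}

\begin{proof}
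We may assume $t>0$. Constants denoted by $C$ depend only on $\omega,t,K,f,u_0$.

\emph{Step 1: the gain from (F).} Let $0<\kappa\le1$ and $\lambda=1+\kappa$. By (F),
\[
f(\lambda v)-\lambda f(v)=\lambda\int_1^\lambda\frac{rvf'(rv)-f(rv)}{r^2}\dd r\ge\kappa(c_f|v|^p-C_f).
\]
Fix $0<c_1\le1/C_0$ with $(3C_0+2)c_1\le2^{-p}c_f$, and let $a=c_1\kappa$. Taking $v=k/\lambda$ and using \eqref{fa}, we obtain
\begin{equation}\label{gain}
\lambda f_a^+(k/\lambda)-f_a^-(k)\le C\kappa-2a|k|^p,\qquad k\in\R .
\end{equation}

\emph{Step 2: one time step.} Let $0<\delta\le a$, and let $\psi$ and $\eps_0\le\delta$ be given by Lemma \ref{lem:shift} on $[0,t]$. For $N\ge1$, set
\[
\Phi(z)=\sqrt{1+N^2z^2}-1,\qquad\Psi(r,x,y)=h(r,x)-\lambda h'(r,y)-\Phi(x-y+\psi(r)).
\]
Let $r<r'=r+\ell$ be in $\cT\cap[0,t]$, let $x,y\in\R$, and put $k=\Phi'(x-y+\psi(r'))$. Write \eqref{sub} for $h$ with the constant $k$, and subtract $\lambda$ times \eqref{super} for $h'$ with the constant $k/\lambda$. By \eqref{gain},
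\begin{align*}
h(r',x)-\lambda h'(r',y)\le\sup_{\gamma,\gamma'}\Big\{&h(r,\gamma(r))-\lambda h'(r,\gamma'(r))+k\big[x-y-\gamma(r)+\gamma'(r)\big]\\
&+X_\eps[\gamma]-\lambda X_{\eps'}[\gamma']-a\cE(\gamma)-a\cE(\gamma')\Big\}+(C\kappa-2a|k|^p)\ell,
\end{align*}
where $\gamma,\gamma'$ are curves on $[r,r']$ ending at $x,y$. Let $\zeta=\gamma-\gamma'+\psi$, so that $k=\Phi'(\zeta(r'))$. Since $\Phi'$ and $\Phi''$ are bounded and $|\dot\psi|\le a$,
\[
k\big[x-y-\gamma(r)+\gamma'(r)\big]\le\Phi(\zeta(r'))-\Phi(\zeta(r))+C_N|\zeta(r')-\zeta(r)|^{q_0}+a(1+|k|^p)\ell .
\]
By H\"older's inequality, $|\zeta(r')-\zeta(r)|^{q_0}\le C\ell^{q_0-1}(\ell+\cE(\gamma)+\cE(\gamma'))$. So if $\ell$ is small enough, depending on $N$ and $a$,
\begin{align*}
\Psi(r',x,y)\le\sup_{\gamma,\gamma'}\Big\{&\Psi(r,\gamma(r),\gamma'(r))+X_\eps[\gamma]-\lambda X_{\eps'}[\gamma']\\
&-\frac a2\big(\cE(\gamma)+\cE(\gamma')\big)-a|\Phi'(\zeta(r'))|^p\ell\Big\}+C\kappa\ell .
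\end{align*}

\emph{Step 3: iteration.} Let $|x|\le K$. Iterate the last inequality along a fine partition $0=t_0<\dots<t_n=t$ in $\cT$, and concatenate the curves. Since $\Phi\ge0=\Phi(0)$ and $\psi(t)=0$,
\begin{equation}\label{iter}
h(t,x)-\lambda h'(t,x)\le\sup_{\gamma,\gamma'}A(\gamma,\gamma')+C\kappa .
\end{equation}
Here $\gamma,\gamma'$ are curves on $[0,t]$ ending at $x$, and
\begin{gather*}
A=h_0(\gamma(0))-\lambda h_0(\gamma'(0))+X_\eps[\gamma]-\lambda X_{\eps'}[\gamma']-\frac a2\big(\cE(\gamma)+\cE(\gamma')\big)-aS,\\
S=\sum_{i=1}^n|\Phi'(\zeta(t_i))|^p(t_i-t_{i-1}).
\end{gather*}
Consider a pair with $A\ge0$. By \eqref{growth} and \eqref{holder},
\[
\cN(\gamma)+\cN(\gamma')+S\le R,
\]
where $R$ depends on $\kappa$ but not on $\delta,\eps,\eps',N$ or the partition. In particular, $\zeta$ is H\"older continuous, with a constant controlled by $R$.

Suppose that $\|\zeta\|_\infty>\eps_0$. Then $|\zeta|\ge\eps_0/2$ on an interval of some length $\tau=\tau(\eps_0,R,t)>0$. We have $|\Phi'(z)|\ge N/2$ for $|z|\ge1/N$. So $S\ge(N/2)^p\tau/2$ if $N\ge2/\eps_0$ and the mesh is at most $\tau/4$. Choose $N$ so large that this exceeds $R$, and then choose the partition. With these choices, $A\ge0$ implies $\|\zeta\|_\infty\le\eps_0$.

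Lemma \ref{lem:shift} now gives $X_\eps[\gamma]-X_{\eps'}[\gamma']\le\delta R$. Also $|\gamma(0)-\gamma'(0)|=|\zeta(0)|\le\delta$. Since $a=c_1\kappa$,
\[
A\le\delta(R+\|u_0\|_\infty)+\kappa\Big(-h_0(\gamma'(0))-X_{\eps'}[\gamma']-\frac{c_1}2\cE(\gamma')\Big)\le\delta(R+\|u_0\|_\infty)+C\kappa,
\]
where we used \eqref{growth} again. This bound is trivial for the pairs with $A<0$. By \eqref{iter} and Lemma \ref{lem:apriori}(a),
\[
h(t,x)-h'(t,x)\le C\kappa+\delta(R+\|u_0\|_\infty).
\]
It remains to choose $\kappa$ small, and then $\delta$ small.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{th:wp}]
\emph{Step 1: the entropy potential.} Proposition \ref{pr:comp} with $\eps=\eps'=0$ shows that $X$ has at most one entropy potential. This gives uniqueness. By Lemma \ref{lem:classical}, $h_\eps$ is an entropy potential for $X_\eps$. So the same proposition shows that for each $t\in\cT$, $h_\eps(t,\cdot)$ converges locally uniformly to a continuous function $h(t,\cdot)$.

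We check that $h$ is an entropy potential for $X$. Write \eqref{sub} for $h_\eps$, restricted to curves with $\cN(\gamma)\le R$ by Lemma \ref{lem:apriori}(b). Take $\psi$ from Lemma \ref{lem:shift}, with $\delta\le1$. The curve $\gamma+\psi$ has the same endpoints as $\gamma$. For small $\eps$, uniformly over these curves,
\[
X_\eps[\gamma]\le X[\gamma+\psi]+C\delta,\qquad\cE(\gamma+\psi)\le\cE(\gamma)+C\delta,\qquad h_\eps(s,\gamma(s))\le h(s,\gamma(s))+\delta,
\]
with $C$ independent of $\delta$. Letting $\eps\to0$ and then $\delta\to0$ gives \eqref{sub} for $h$. For \eqref{super}, use $X[\gamma-\psi]\le X_\eps[\gamma]+C\delta$ instead. By uniqueness, $h$ does not depend on $\rho$.

\emph{Step 2: $\partial_xh$ is a function.} Equation \eqref{HJ} holds a.e. So for $T\in\cT$,
\[
\int_0^T\!\!\int_{-K}^Kf(u_\eps)\dd x\dd t=\int_{-K}^K\big(h_0(x)-h_\eps(T,x)+X_\eps[\bar x|_{[0,T]}]\big)\dd x .
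\]
This is bounded in $\eps$, by Lemma \ref{lem:apriori}(a) and \eqref{growth}. By \eqref{coer}, $u_\eps$ is bounded in $L^p_\loc([0,\infty)\times\R)$. Since $h_\eps\to h$ in $L^1_\loc$, it converges weakly to $u:=\partial_xh\in L^p_\loc$. For a.e.\ $t$, the function $h(t,\cdot)$ is absolutely continuous with derivative $u(t,\cdot)$. A jointly measurable version of $u$ is obtained from the difference quotients of $h$.

\emph{Step 3: identification of the flux.} Let $v=h-L$. We claim that
\begin{equation}\label{flux}
\partial_tv=-f(u)\qquad\text{in }\cD'((0,\infty)\times\R).
\end{equation}
Fix $k$, a rational $a\le1/C_0$, and a compact subset of $(0,\infty)\times\R$. Consider \eqref{sub} with $s=t-\ell$, for $(t,x)$ in this set. By Lemma \ref{lem:apriori}(b) and \eqref{holder}, when $\ell$ is small, only curves with $\|\gamma-x\|_\infty<\ell^{1/(2p)}$ matter. Let
\[
M_\ell(s,x)=\sup_{0<|d|<\ell^{1/(2p)}}\Big|\frac1d\int_x^{x+d}(u(s,y)-k)\dd y\Big| .
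\]
With $d=\gamma(s)-x$, we have $\cE(\gamma)\ge|d|^q\ell^{1-q}$. Therefore, for a.e.\ $s$,
\[
h(s,\gamma(s))-h(s,x)-kd-\frac a2\cE(\gamma)\le|d|\,M_\ell(s,x)-\frac a2|d|^q\ell^{1-q}\le\ell\,(a/2)^*M_\ell(s,x)^p .
\]
Since $X[\bar x]=L(t,x)-L(s,x)$, inequality \eqref{sub} gives, for a.e.\ $(t,x)$,
\[
\frac{v(t,x)-v(t-\ell,x)}\ell\le-f_a^-(k)+(a/2)^*M_\ell(t-\ell,x)^p+\xi_{\ell,a/2}(t,x).
\]
By Lebesgue's differentiation theorem and the Hardy--Littlewood maximal inequality in $L^p$, we have $M_\ell^p\to|u-k|^p$ in $L^1_\loc$. Let $\ell=\ell_j\to0$ and use Proposition \ref{pr:version}(b). Arguing in the same way with \eqref{super}, we obtain, in the sense of distributions,
\[
-f_a^+(k)-(a/2)^*|u-k|^p\le\partial_tv\le-f_a^-(k)+(a/2)^*|u-k|^p .
\]
Hence $\partial_tv$ is a locally integrable function, and these inequalities hold a.e., simultaneously for all rational $k$ and $a$. At such a point, use \eqref{fa}, let $k\to u(t,x)$, and then let $a\to0$. This proves \eqref{flux}.

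\emph{Step 4: conclusion.} Since $0\in\cT$, Proposition \ref{pr:version}(a) shows that $X[\gamma]\to0$ as $t\downarrow0$, uniformly over curves on $[0,t]$ with $\cN(\gamma)\le R$. By \eqref{sub} and \eqref{super} with $k=s=0$, and Lemma \ref{lem:apriori}(b), it follows that $v(t,\cdot)\to h_0$ locally uniformly as $t\downarrow0$ in $\cT$. With \eqref{flux}, this gives
\[
h(t,x)=h_0(x)+L(t,x)-\int_0^tf(u(r,x))\dd r\qquad\text{for a.e. }(t,x).
\]
Multiplying by $\partial_t\partial_x\varphi$ and integrating over $t>0$ yields \eqref{weak}. This proves (i). Next,
\[
f(u_\eps)=G_\eps-\partial_th_\eps\longrightarrow\partial_tL-\partial_th=f(u)\qquad\text{in }\cD',
\]
which completes the proof of (ii). Finally, the inequality in (iii) holds for Kruzhkov solutions with the same source term \cite{Kr}. It is preserved by weak limits, by convexity.
\end{proof}

\begin{rem}
When $\dot X=0$, statement (ii) shows that the entropy solution of Definition \ref{df:ent} is Kruzhkov's solution. When $f$ is convex, with Legendre transform $f^*$, the argument of Step 1 also applies to the classical Lax--Oleinik formula for $h_\eps$. It gives
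\[
h(t,x)=\inf_{\gamma(t)=x}\Big\{h_0(\gamma(0))+\int_0^tf^*(\dot\gamma)\dd r+X[\gamma]\Big\},\qquad t\in\cT .
\]
\end{rem}

\section{Necessary conditions for a random field solution}\label{sec:nec}

In this section the triplet is arbitrary, and we only use the lower bound in \eqref{coer}. A \emph{solution in an open set $O$} is a function $u$ with $f(u)\in L^1_\loc(O)$ and $\partial_tu+\partial_xf(u)=\dot X$ in $\cD'(O)$. No entropy condition, initial condition, growth condition or measurability in $\omega$ is required.

\begin{theo}\label{th:nec}
Let $f$ be continuous, with $f(u)\ge c|u|^p-C$ for some $c>0$.
\begin{itemize}
\item[(i)] If \emph{(H1)} fails, then a.s.\ there is no solution in any nonempty open set.
\item[(ii)] If \emph{(H2)} fails, then a.s.\ there is no solution in any strip $(t_1,t_2)\times\R$.
\end{itemize}
\end{theo}

\subsection{A solution controls the noise along curves}

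\begin{lem}\label{lem:test}
Let $O=(t_1,t_2)\times U$, where $U$ is an open interval, and let $[s,t]\subset(t_1,t_2)$ and $x_0\in U$. Let $\Gamma$ be a countable family of Lipschitz curves $[s,t]\to U$ that start and end at $x_0$. Almost surely, if there is a solution in $O$, then
\[
\inf_{\gamma\in\Gamma}\frac{\scal{\dot X}{\chi_\gamma}}{1+\cE(\gamma)}>-\infty .
\]
\end{lem}

\begin{proof}
Let $[x_0-d,x_0+d]\subset U$. Let $H$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-d]$ and to $1$ on $[d,\infty)$. Let $\theta\in\cD((t_1,t_2))$ take values in $[0,1]$ and equal $1$ near $[s,t]$. Extend $\gamma\in\Gamma$ by the value $x_0$, and let $\gamma_n\to\gamma$ be mollifications, so that $\cE(\gamma_n)\le\cE(\gamma)$. For large $n$, the function
\[
\varphi_n(r,y)=\theta(r)\big[H(n(\gamma_n(r)-y))-H(x_0-y)\big]
\]
belongs to $\cD(O)$, and $\gamma_n=x_0$ on the support of $\theta'$. If $u$ is a solution in $O$, then
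\begin{align*}
\scal{\dot X}{\varphi_n}={}&\iint\theta\,nH'(n(\gamma_n-y))\,\big(f(u)-u\dot\gamma_n\big)\\
&-\iint\Big(u\,\theta'\big[H(n(x_0-y))-H(x_0-y)\big]+f(u)\,\theta H'(x_0-y)\Big).
\end{align*}
Since $f(u)-uv\ge-C(1+|v|^q)$, the first integral is at least $-C(1+\cE(\gamma))$. The second is bounded by a constant times the integral of $|u|+|f(u)|$ over $\operatorname{supp}\theta\times[x_0-d,x_0+d]$.

As $n\to\infty$, $\varphi_n\to\chi_\gamma+\varphi_*$ boundedly a.e., where $\varphi_*$ does not depend on $\gamma$. So $\scal{\dot X}{\varphi_n}\to\scal{\dot X}{\chi_\gamma}+\scal{\dot X}{\varphi_*}$ a.s.\ along a deterministic subsequence. The exceptional null sets do not depend on $u$, and the lemma follows.
\end{proof}

\subsection{The small jumps}

\begin{proof}[Proof of Theorem \ref{th:nec}(i)]
Every nonempty open set contains a rectangle with rational vertices, and affine changes of the two variables multiply $V$ by a constant. By Lemma \ref{lem:test}, it therefore suffices to construct random polygonal curves $\gamma_n:[0,1]\to(-1,1)$ with the following properties. They vanish at $0$ and $1$, each takes finitely many values, $\cE(\gamma_n)$ is bounded by a constant, and $\scal{\dot X}{\chi_{\gamma_n}}\to-\infty$ in probability. The drift and the jumps larger than $1$ have finite total variation on $[0,1]\times[-1,1]$. So we may replace $X$ by the remaining centered noise $Y$.

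Let $v_k=V(16^{-k})$ and $\Sigma_k=\sum_{j\le k}v_j^{2/3}$. Since (H1) fails, $\Sigma_k\to\infty$. Set $s_k=c_0v_k^{1/3}/\Sigma_k$, with $c_0$ such that $s_0=1/2$. This sequence is nonincreasing, and
\begin{equation}\label{abel}
\sum_ks_k^2=c_0^2\sum_k\frac{v_k^{2/3}}{\Sigma_k^2}<\infty,\qquad\sum_k\sqrt{v_ks_k}=\sqrt{c_0}\sum_k\frac{v_k^{2/3}}{\Sigma_k^{1/2}}=\infty .
\end{equation}
Let $\delta_k=4^{-k}s_k$, so that $\sum_{j>k}\delta_j\le\delta_k/3$.

Start from $\gamma_0=0$. Given $\gamma_k$, consider each interval $I=[i4^{-k},(i+1)4^{-k}]\subset[0,1]$, with midpoint $t_I$, and the parallelogram
\[
P_I=\big\{(r,y):|r-t_I|\le4^{-k}/8,\ |y-\gamma_k(r)|\le\delta_k/4\big\},\qquad|P_I|=16^{-k}s_k/8 .
\]
Let $\Lambda_I$ be the tent function on $I$ of height $1$. On $I$, set $\gamma_{k+1}=\gamma_k+\delta_k\Lambda_I$ if $Y(P_I)<0$, and $\gamma_{k+1}=\gamma_k-\delta_k\Lambda_I$ otherwise. The derivatives $\dot\gamma_{k+1}-\dot\gamma_k$ are martingale differences on $[0,1]$ of modulus $2s_k$. By Burkholder's inequality and \eqref{abel}, $\cE(\gamma_n)$ is bounded by a constant.

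For $|r-t_I|\le4^{-k}/8$, we have $\Lambda_I(r)\ge3/4$. Above such $r$, all later curves and parallelograms are thus at distance at least $(3/4-1/3)\delta_k>\delta_k/4$ from $\gamma_k(r)$, on the side that was chosen. So all the parallelograms are disjoint. Moreover, for $n>k$, the set
\[
A_n=\{(r,y):0<r\le1,\ -1<y\le\gamma_n(r)\}
\]
contains $P_I$ if $Y(P_I)<0$, and does not meet it otherwise. Hence
\[
Y(A_n)=-\sum_IY(P_I)_-+Y\Big(A_n\setminus\bigcup_IP_I\Big),
\]
where $I$ runs over the intervals of the levels $k<n$.

Each parallelogram is determined by the noise in the earlier ones, is disjoint from them, and has a deterministic area. So the variables $Y(P_I)$ are independent, and the sum above has variance at most $2V(1)$. Given these variables, the last term is centered, with variance at most $2V(1)$. It remains to show that $\sum_I\E\,Y(P_I)_-=\infty$.

Let $I$ have level $k$, and let $\xi$ be the part of $Y(P_I)$ that comes from $W$ and the jumps with $|z|\le16^{-k}$. Its variance is $\varsigma^2=v_k|P_I|$, and $\E\xi^4\le3\varsigma^4+16^{-2k}\varsigma^2$. By the inequalities of Jensen and H\"older,
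\[
2\,\E\,Y(P_I)_-=\E|Y(P_I)|\ge\E|\xi|\ge\frac{(\E\xi^2)^{3/2}}{(\E\xi^4)^{1/2}}\ge\frac{\varsigma^2}{2\varsigma+16^{-k}}\ge\frac{\varsigma-16^{-k}}2 .
\]
The $4^k$ intervals of level $k$ thus contribute at least $\frac14(\sqrt{v_ks_k/8}-4^{-k})$. The sum over $k$ diverges by \eqref{abel}. By Chebyshev's inequality, $Y(A_n)-Y(A_0)\to-\infty$ in probability, as required.
\end{proof}

\subsection{The large jumps}

\begin{proof}[Proof of Theorem \ref{th:nec}(ii)]
We may fix rational $t_1<s<s'<t'<t<t_2$. Let $\Lambda:[s,t]\to[0,1]$ be Lipschitz, zero at $s$ and $t$, and equal to $1$ on $[s',t']$. Set
\[
T_n=\scal{\dot X}{\chi_{n\Lambda}+\chi_{-n\Lambda}}.
\]
Since $\cE(\pm n\Lambda)=Cn^q$, Lemma \ref{lem:test} reduces the claim to showing that the event $E=\{\inf_nT_n/n^q>-\infty\}$ has probability $0$.

For each $M$, the contribution to $T_n$ of the noise in $\{|y|\le M\}$ converges a.s., because it is made of the values of $X$ on two increasing sequences of subsets of a bounded set. So $E$ is a tail event. Suppose that $\PR(E)=1$. The reflection $y\mapsto-y$ of the noise changes $(T_n)$ into $(-T_n)$. Hence $T_n=O(n^q)$ a.s.

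Let $\xi_i=X((s',t']\times(i-1,i])$. Then $T_n=\xi_1+\dots+\xi_n+T_n'$, where the sequence $(T_n')$ is independent of $(\xi_i)$. Replace $(\xi_i)$ by an independent copy $(\xi_i')$ and subtract. We obtain $\sum_{i\le n}(\xi_i-\xi_i')=O(n^q)$, and so $\xi_n-\xi_n'=O(n^q)$ a.s. By the Borel--Cantelli lemma, $\E|\xi_1-\xi_1'|^{1/q}<\infty$. An infinitely divisible law has a finite moment of a given positive order if and only if its L\'evy measure restricted to $\{|z|>1\}$ does \cite[Theorem 25.3]{Sa}. Hence (H2) holds, a contradiction.
\end{proof}

A random field solution is a.s.\ a solution in $(0,\infty)\times\R$, since \eqref{weak} holds simultaneously for a countable dense set of test functions. Theorems \ref{th:wp} and \ref{th:nec} therefore give the main result.

\begin{theo}\label{th:main}
Assume \emph{(F)}. Let $\dot X$ be any L\'evy white noise, and let $u_0\in L^\infty(\R)$. Equation \eqref{eq} has a random field solution if and only if \emph{(H1)} and \emph{(H2)} hold. In that case it has a unique entropy solution, which is the limit of the Kruzhkov solutions driven by the mollified noise.
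\end{theo}

\begin{rem}
The bound in Lemma \ref{lem:test} depends on $u$ only through the integral of $|u|+|f(u)|$ over a fixed compact set. So it also applies to any sequence with $f(u_n)$ bounded in $L^1_\loc(O)$ and $\partial_tu_n+\partial_xf(u_n)\to\dot X$ in $\cD'(O)$. Under (F), when (H1) fails, no approximation scheme that is consistent in this sense can stay bounded in $L^p$ on any open set.
\end{rem}

\section{Examples}\label{sec:ex}

\subsection{The Burgers equation with stable noise}

Let $0<\alpha<2$. An $\alpha$-stable white noise has $\sigma=0$ and
\[
\nu(\mathrm dz)=\big(c_+\one_{\{z>0\}}+c_-\one_{\{z<0\}}\big)|z|^{-1-\alpha}\dd z,\qquad c_++c_->0 .
\]
The case $\alpha=2$ is Gaussian white noise.

\begin{theo}\label{th:stable}
Assume \emph{(F)}, and let $\dot X$ be $\alpha$-stable, with $0<\alpha\le2$ and any skewness. Equation \eqref{eq} has a random field solution if and only if $1-1/p<\alpha<2$, and it then has a unique entropy solution. For the inviscid Burgers equation, this range is $1/2<\alpha<2$.
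\end{theo}

\begin{proof}
For $\alpha<2$, we have $V(r)=Cr^{2-\alpha}$, so (H1) holds, and (H2) is equivalent to $\alpha>1/q$. For $\alpha=2$, $V$ is a positive constant and (H1) fails. Apply Theorem \ref{th:main}.
\end{proof}

By contrast, the fundamental solution of $\partial_t+c\,\partial_x$ is not a function. By \cite[Section 5]{DH}, the generalized solution of the transport equation with symmetric $\alpha$-stable noise has no random field representation, whatever the value of $\alpha\in(0,2)$.

\subsection{Noises close to the Gaussian one}

Let $\sigma=0$ and
\[
\nu(\mathrm dz)=|z|^{-3}\big(\log(1/|z|)\big)^{-\beta}\one_{\{|z|<1/2\}}\dd z .
\]
This is a L\'evy measure if and only if $\beta>1$. In that case $V(r)$ is a constant multiple of $(\log(1/r))^{1-\beta}$ for $r<1/2$. For every flux satisfying (F), Theorem \ref{th:main} shows that there is a random field solution if and only if $\beta>5/2$. So there are pure jump noises with bounded jumps for which \eqref{eq} has no solution in any open set.

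\subsection{Non-convex fluxes}

Every polynomial of even degree $p\ge2$ with positive leading coefficient satisfies (F), for instance $f(u)=u^4-u^2$. The change $(u,\dot X)\mapsto(-u,-\dot X)$ covers negative leading coefficients, such as the traffic flux $u(1-u)$. For all these fluxes, the criterion is (H1) together with $\int_{|z|>1}|z|^{1-1/p}\nu(\mathrm dz)<\infty$. Both halves of our proof use the coercivity of $f$, so they do not cover fluxes such as $u^3$.

\end{document}
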